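# Fermi liquids in three dimensions down to exponentially small temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the weakly interacting Fermi gas with a regular Fermi surface, in every dimension $d\ge2$, for all real couplings with $|\lambda|\log\beta\le c$. We prove analyticity, clustering and a uniform $C^1$ bound on the self-energy. For curved Fermi surfaces we also prove the uniform $C^2$ bound of Salmhofer's Fermi liquid criterion. No sectors and no counterterms are used. The main new tool is an operator-norm estimate for the branches of the fermionic tree expansion, which exploits the fact that every branch is odd.

## 1. Introduction

### 1.1 The result

Consider spin-$\frac12$ fermions on $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with Hamiltonian

$$H=\sum_{\mathbf k,s}e(\mathbf k)a^*_{\mathbf ks}a_{\mathbf ks}+\lambda V,\qquad V=L^{-d}\!\!\sum_{\mathbf k_1+\mathbf k_2=\mathbf k_3+\mathbf k_4}\sum_{s,s'}v(\mathbf k_1,\dots,\mathbf k_4)\,a^*_{\mathbf k_1s}a^*_{\mathbf k_2s'}a_{\mathbf k_4s'}a_{\mathbf k_3s}.$$

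Momenta lie in $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. The dispersion $e$ is smooth and real, and includes the chemical potential. The kernel $v$ is smooth, with $\overline{v(\mathbf k_1,\mathbf k_2,\mathbf k_3,\mathbf k_4)}=v(\mathbf k_3,\mathbf k_4,\mathbf k_1,\mathbf k_2)$. We use two hypotheses on the Fermi surface $\{e=0\}$.

* **(R)** $\nabla e\neq0$ on the Fermi surface.
* **(K)** Either $d\ge3$ and at least two principal curvatures are nonzero at every point, or $d=2$ and the Fermi surface is one centrally symmetric convex curve with nonvanishing curvature.

Let $Z_L=\operatorname{Tr}e^{-\beta H}$. Let $S_m^T$ be the truncated time-ordered $m$-point Schwinger functions. Let $G(k)$ be the Fourier transform of the two-point function, where $k=(k_0,\mathbf k)$ and $k_0\in\frac\pi\beta(2\mathbb Z+1)$.

**Theorem.** *Let $d\ge2$ and assume (R). There are $c,C>0$, depending only on $d,e,v$, such that the following holds for all $\beta\ge2$. Put $I_\beta=\{\lambda\in\mathbb R:|\lambda|\log\beta\le c\}$.*

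*(a) There is a complex neighbourhood of $I_\beta$, independent of $L$, on which $Z_L\ne0$ for all $L\ge\beta$. On it the pressure and all $S^T_m$ converge as $L\to\infty$ to holomorphic functions of $\lambda$. For $\beta\le L\le\infty$,*

$$\sum_{\mathbf x_2,\dots,\mathbf x_m}\ \sup_{\rm times}|S_m^T(x_1,\dots,x_m)|\le m!\,\beta^{Cm}.$$

*(b) For $\lambda\in I_\beta$ and $\beta\le L\le\infty$ there is $\Sigma\in C^2(\mathbb R\times\mathbb T^d)$, with $\Sigma(-k_0,\mathbf k)=\overline{\Sigma(k_0,\mathbf k)}$, such that*

$$G(k)=\frac1{ik_0+e(\mathbf k)+\Sigma(k)},\qquad\|\Sigma\|_{C^1}\le C|\lambda|.$$

*(c) If (K) also holds, then*

$$\|\Sigma\|_{C^2}\le C\big(|\lambda|+\lambda^2\log^2\beta\big),\qquad\|\partial_{k_0}\Sigma\|_\infty\le C\lambda^2 .$$

By (a), pair and spin correlations are summable, so there is no superconducting or magnetic long-range order for $\beta\le e^{c/|\lambda|}$. BCS theory predicts that this range is optimal for attractive interactions, up to the value of $c$. By (c), the interacting Fermi surface $\{e+\Sigma(0,\cdot)=0\}$ is $C^2$-close to the free one and the quasiparticle weight is $1+O(\lambda^2)$, uniformly in this range.

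**Examples.**

* The Hubbard model has $e=-2\sum_a\cos k_a-\mu$ and $v=\frac12$. In $d=3$, (R) holds for $\mu\ne\pm2,\pm6$, including half filling, and (K) holds for $2<|\mu|<6$. In $d=2$ both hold for $0<|\mu|<4$.
* Jellium with a rapidly decaying pair potential $\phi$ and a smooth ultraviolet cutoff $U=u^2$, as in [FKT1], is also covered. Rescale so that $u$ is supported in $|\mathbf k|<\pi/2$. Take $v=\frac12\hat\phi(\mathbf k_1-\mathbf k_3)\prod_iu(\mathbf k_i)$, and extend $e$ positively outside the support of $u$. The added modes decouple.

### 1.2 Previous results

In $d=2$, the sector method of [FMRT] led to three constructions:

* Disertori and Rivasseau [DR] treated jellium for $|\lambda|\log\beta\le c$.
* Benfatto, Giuliani and Mastropietro [BGM] treated the Hubbard model at low filling in the same range.
* Feldman, Knörrer and Trubowitz [FKT2] treated asymmetric Fermi curves at zero temperature, building on the single scale analysis that starts with [FKT1].

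In $d\ge3$ the sector method does not give convergence. The model is understood order by order in perturbation theory [FST, S]. Magnen and Rivasseau [MR] controlled one scale in $d=3$. Disertori, Magnen and Rivasseau [DMR1] summed the contributions that need no renormalization. The renormalization and the self-energy bounds of Salmhofer's criterion [S] were left open; see [DMR2]. To my knowledge, the full model in $d\ge3$ had been constructed only for temperatures above a power of $|\lambda|$ (see [PS]).

The Theorem reaches exponentially small temperatures in all these dimensions. Parts (a) and (b) need no convexity, symmetry or absence of nesting. In $d=2$, the Theorem removes the low-filling restriction from the construction in [BGM].

We treat the given Hamiltonian at real coupling and let its Fermi surface move, as in [BGM]. We do not claim convergence of a renormalized power series on a full complex disc, which is how [S] formulates existence. We make no claim about zero temperature.

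### 1.3 The idea

The usual tree expansion bounds tree lines in $L^1$, as in [FKT1]. For a propagator of scale $\varepsilon$ this loses a power of $\varepsilon$ compared with its $L^2$ operator norm $\varepsilon^{-1}$.

We represent the fields in the loop determinants by bounded operators. Each branch of the tree is then an *odd* operator $F$. So $F^*F$ is dominated by the anticommutator $\{F^*,F\}$, in which at least one field is contracted. That contraction lets us use $L^2$ bounds along the branch.

For a branch with $n$ fields, this gives the correct power counting at a cost $\sqrt{n!}$. We use it only for $n\lesssim\log\beta$. Larger trees are cut into pieces of that size, and each cut costs a power of $\beta$, which is a constant per field. The total loss is $\min(n,\log\beta)^{n/2}$, and the condition $|\lambda|\log\beta\le c$ absorbs it.

Bounding odd operators by anticommutators is an idea of Bell, used in other problems by Christiansen [C] and Visconti [V]. The operator representation is that of Osterwalder and Schrader [OS]. The norm in §3.2 is modelled on Agmon and Hörmander [AH].

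## 2. Tree diagrams and the main estimate

Throughout, $L\ge\beta\ge2$ and

$$N=d+1,\qquad J=\lceil\log_4\beta\rceil,\qquad\varepsilon_j=4^{-j}.$$

Thus $1/(4\beta)<\varepsilon_J\le1/\beta<\varepsilon_{J-1}$. Constants $C$ do not depend on $\beta,L,\lambda$, scales or diagrams.

Let $X=(\mathbb R/\beta\mathbb Z)\times\Lambda$. Fields are antiperiodic in time, and $X^*\subset\mathbb R\times\mathbb T^d$ is the set of their momenta. Write $\int_k=(\beta L^d)^{-1}\sum_{k\in X^*}$ and $\check g(x)=\int_ke^{ikx}g(k)$.

By (R), fix $\delta_0>0$ such that $\{|e|\le2\delta_0\}$ is covered by finitely many cubes, on each of which one partial derivative satisfies $|\partial_ae|\ge2\delta_0$. A *shell of width $t$* is a set

$$\mathcal S_t=\{k:|k_0|\le t,\ |E(\mathbf k)|\le t\},\qquad E\text{ real},\quad\|E-e\|_{C^1}\le\delta_0 .$$

A *propagator of scale* $\varepsilon\in[1/\beta,1]$ is a function $g\in C^N(\mathbb R\times\mathbb T^d)$, supported in a shell of width $3\varepsilon$, with

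$$|\partial^\alpha g|\le A_0\,\varepsilon^{-1-|\alpha|}\qquad(|\alpha|\le N).$$

The constant $A_0$ is fixed in §4.3.

A *tree diagram* $T$ is a finite tree in which each vertex $u$ has a position $x_u\in X$ and an even number of legs. A leg $f$ at $u$ has a spin $s_f$, a type ($\psi$ or $\bar\psi$) and a fixed offset $z_f\in\mathbb R\times\mathbb Z^d$. It sits at $y_f=x_u+z_f$. Put $\rho_u=\max_f|z_f|$, the maximum over the legs at $u$. There are three kinds of legs.

1. *Ends of tree lines.* A line $\ell$ joins a $\psi$-leg $f$ to a $\bar\psi$-leg $f'$ of the same spin. It carries $\check g_\ell(y_f-y_{f'})$, with $g_\ell$ a propagator of scale $\varepsilon_\ell$.
2. *Loop legs.* These are partitioned into groups. A group $\gamma$ has $n_\gamma$ legs, half of each type, a propagator $g_\gamma$ of scale $\varepsilon_\gamma$, and real unit vectors $\xi_f$. It carries $\det\big[\delta_{s_fs_{f'}}(\xi_f\cdot\xi_{f'})\,\check g_\gamma(y_f-y_{f'})\big]$, with rows indexed by its $\psi$-legs and columns by its $\bar\psi$-legs.
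3. *External legs.* These carry Grassmann fields.

The value of $T$ is the integral of the product of all these factors over all $x_u$. Let $\|T\|$ be the total variation of its kernel, divided by $\beta L^d$. Let $\varepsilon(T)$ be the smallest scale of a tree line, or $1$ if there is none. The *weight* of $T$ is

$$w(T)=\prod_u(1+\rho_u)^N\ \prod_\ell\frac A{\varepsilon_\ell}\ \prod_\gamma\big(A^2\varepsilon_\gamma\min(n_\gamma,J)\big)^{n_\gamma/2}.\tag{1}$$

**Proposition 1.** *Let $A$ be sufficiently large, depending on $d,e,A_0$.*

*(i) If $T$ has $m\ge0$ external legs, then $\|T\|\le\beta^{Am}w(T)$.*

*(ii) If $m=2$, the Fourier transform of the kernel extends to a function $\hat T$ on $\mathbb R\times\mathbb T^d$ with*

$$|\partial^\alpha\hat T|\le A\,\varepsilon(T)^{-|\alpha|}w(T)\qquad(|\alpha|\le N).$$

## 3. Proof of Proposition 1

In this section the constants $C$ do not depend on $A$.

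### 3.1 Loop legs as operators

To a leg $f\in\gamma$ attach the vector

$$u_f(y)=(\beta L^d)^{-1/2}\Big(e^{\pm iky}\sqrt{g_\gamma(k)}\Big)_{k\in X^*\cap\,\operatorname{supp}g_\gamma}\otimes\delta_{s_f}\otimes\xi_f ,$$

with sign $+$ for $\psi$ and $-$ for $\bar\psi$, and any fixed choice of square root. It lies in a finite-dimensional coordinate space $\mathfrak k_\gamma$. The entries of the determinant are the bilinear products $u_f(y_f)\cdot u_{f'}(y_{f'})$.

Take a fermionic Fock space $\mathcal F$, with vacuum $\Omega$ and two annihilation operators $c_i,d_i$ for each coordinate $i$ of $\bigoplus_\gamma\mathfrak k_\gamma$. Put

$$b_{i,+}=(c_i+d_i^*)/\sqrt2,\qquad b_{i,-}=(c_i^*-d_i)/\sqrt2 .$$

With $p=(i,\pm)$, these operators satisfy $\{b_p,b_q\}=0$ and $\{b_p^*,b_q\}=\delta_{pq}$. Also $\langle\Omega,b_{i,+}b_{j,-}\Omega\rangle=\delta_{ij}/2$, and pairs of equal sign have zero expectation.

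Let $\mathfrak h_\gamma=\mathfrak k_\gamma\oplus\mathfrak k_\gamma$. Let $\varphi_f$ be $\sqrt2\,u_f$, placed in the summand $\pm$ of $\mathfrak h_\gamma$, and put $b(\varphi)=\sum_p\varphi_pb_p$. By Wick's rule,

$$\prod_\gamma\det[\cdots]=\pm\Big\langle\Omega,\prod_fb(\varphi_f(y_f))\,\Omega\Big\rangle .\tag{2}$$

The factors anticommute. We may therefore reorder them freely, up to a sign independent of the positions.

For a set $I$ of indices $p$, let $\partial_I$ be the iterated left derivative on polynomials in the $b_p$.

**Lemma 2.** *If $F$ is a homogeneous polynomial of odd degree in the $b_p$, then*

$$F^*F\le\sum_{I\ne\emptyset}(\partial_IF)^*\,\partial_IF .$$

*Proof.* For $F$ homogeneous of degree $n$,

$$FF^*=\sum_I(-1)^{n-|I|}(\partial_IF)^*\,\partial_IF .$$

Indeed, both sides come from sesquilinear forms. So it suffices to consider two monomials $b_Pb_Q$ and $b_Pb_{Q'}$, with $P,Q,Q'$ disjoint and $|Q|=|Q'|$. For these the identity follows from $b_Pb_P^*=\prod_{p\in P}(1-b_p^*b_p)$ and $b_Qb_{Q'}^*=(-1)^{|Q|}b_{Q'}^*b_Q$.

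For odd $n$, the term $I=\emptyset$ equals $-F^*F$. Move it to the left side, drop $FF^*\ge0$, and replace all signs by $+$. ∎

### 3.2 A scale-invariant norm

**Lemma 3.** *Let $t\ge1/\beta$. Then $\int_k1_{\mathcal S_t}\le Ct^2$. If $h$ is an antiperiodic Hilbert-space-valued function supported in a ball of radius $R\ge1$ in $X$, then*

$$\int_k1_{\mathcal S_t}(\pm k)\,\|\hat h(k)\|^2\le C\min(1,tR)^2\,\|h\|_2^2 .$$

*Proof.* By the choice of $\delta_0$, the set $\{|E|\le t\}$ is a union of boundedly many pieces with the following property: for some axis $a$, the piece meets each line parallel to that axis within an interval of length $Ct$. (For $t>\delta_0$ this is trivial.) Since $t\ge1/\beta\ge1/L$, the normalized sum over $(k_0,k_a)$, with the other components fixed, has mass at most $Ct^2$. This gives the first claim.

For the second, apply Cauchy–Schwarz in $(x_0,x_a)$, which costs $CR^2$, and Plancherel in the other variables. This gives $Ct^2R^2\|h\|_2^2$. Plancherel alone gives $\|h\|_2^2$. ∎

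Let $\Phi$ be a continuous antiperiodic function on $X$ whose values are operators between two Hilbert spaces. Define $\|\Phi\|_*$ as the smallest constant such that

$$\sup_x\|\Phi(x)\|\le\|\Phi\|_*,\qquad\Big\|\int\Phi(x)h(x)\,dx\Big\|\le\|\Phi\|_*\,R\,\|h\|_2$$

for all $R\ge1$ and all antiperiodic vector-valued $h$ supported in a ball of radius $R$. This norm is unchanged by translations and by tensoring with an identity. For periodic operator-valued $B$,

$$\|\Phi B\|_*\le\|\Phi\|_*\|B\|_\infty .\tag{3}$$

**Lemma 4.** *Regard $\varphi_f(x)$ as the map $\zeta\mapsto\varphi_f(x)\otimes\zeta$. Then $\|\varphi_f\|_*\le C\varepsilon_\gamma^{1/2}$ for $f\in\gamma$. If $g$ is a propagator of scale $\varepsilon$, then*

$$\|\check g(\pm\,\cdot)*\Phi\|_*\le C\varepsilon^{-1}\|\Phi\|_* .$$

*Proof.* We have $\|\varphi_f(x)\|^2=2\int_k|g_\gamma|$ and $\|\int\varphi_f\otimes h\|^2=2\int_k|g_\gamma(k)|\,\|\hat h(\mp k)\|^2$. Lemma 3 gives the first claim.

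For any antiperiodic $\tilde h$, any $x_*\in X$ and any $\rho\ge1$, a decomposition into dyadic annuli gives

$$\Big\|\int\Phi\tilde h\Big\|\le C\rho\,\|\Phi\|_*\,\big\|(1+\operatorname{dist}(\cdot,x_*)/\rho)^2\,\tilde h\big\|_2 .\tag{4}$$

Let $\omega_a(x)=(e^{iq_ax_a}-1)/q_a$, with $q_0=2\pi/\beta$ and $q_a=2\pi/L$ for $a\ge1$. Then $\max_a|\omega_a(x)|$ is comparable to $\operatorname{dist}(x,0)$, and

$$\omega_a(x+y)=\omega_a(y)+e^{iq_ay_a}\omega_a(x).$$

Multiplication by $\omega_a$ is a difference quotient in momentum space, with step at most $2\pi\varepsilon$. So for $i\le2$, the Fourier transform of $\omega_a^i\check g$ is bounded by $C\varepsilon^{-1-i}$ and supported in a shell of width $C\varepsilon$.

The two signs are treated alike; take $+$. Let $h$ be supported in the ball of radius $R$ about $x_*$. Put $\tilde h=\check g(-\,\cdot)*h$ and $\rho=\max(R,1/\varepsilon)$. Distribute the weight between $\check g$ and $h$ by the last identity, and apply Lemma 3 to each term. The weighted norm in (4) is then at most

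$$C\varepsilon^{-1}\min(1,\varepsilon R)\|h\|_2=C\varepsilon^{-1}(R/\rho)\|h\|_2 .$$

Hence $\|\int(\check g*\Phi)h\|=\|\int\Phi\tilde h\|\le C\varepsilon^{-1}\|\Phi\|_*R\|h\|_2$.

For the supremum bound, use (4) with $\tilde h=\check g(x_*-\cdot)\zeta$ and $\rho=1/\varepsilon$. The weighted norm is at most $C\|\zeta\|$, by Plancherel and the first part of Lemma 3. ∎

### 3.3 Branches

A *branch* is an operator-valued function defined recursively. It is either a loop leg, $F(x)=b(\varphi_f(x))$, or a line followed by a vertex carrying an odd number of branches:

$$F(x)=\int\check g_\ell(\pm(x-y)+z)\prod_iF_i(y+z_i)\,dy .\tag{5}$$

Every branch is a homogeneous polynomial of odd degree in the $b_p$. Since vertices have even degree, any part of a diagram that hangs from one line and has no external legs is a branch.

Let $|F|$ be the number of lines and loop legs of $F$. Let $n_\gamma(F)$ be the number of its loop legs in $\gamma$. Let $\pi(F)$ be the product of $\varepsilon_\ell^{-1}$ over its lines and of $\varepsilon_\gamma^{1/2}$ over its loop legs.

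**Lemma 5.** $\ \|F\|_\infty\le C^{|F|}\,\pi(F)\prod_\gamma\sqrt{n_\gamma(F)!}$.

*Proof.* Let $S$ be a nonempty set of loop legs of $F$. Define

$$F_S(x):\ \mathcal F\to\Big(\bigotimes_{f\in S}\mathfrak h_{\gamma(f)}\Big)\otimes\mathcal F$$

by replacing $b(\varphi_f)$, for each $f\in S$, with tensoring by $\varphi_f$.

Let $\mathbf e_I$ be the standard orthonormal basis of the exterior algebra of $\bigoplus_\gamma\mathfrak h_\gamma$. By Leibniz's rule,

$$\sum_{I\neq\emptyset}\mathbf e_I\otimes\partial_IF(x)=\sum_{S\ne\emptyset}\pm(\wedge\otimes1)F_S(x),$$

where $\wedge$ maps tensor products to wedge products. The spaces $\mathfrak h_\gamma$ are orthogonal, so this map has norm at most $\prod_\gamma\sqrt{|S\cap\gamma|!}$. Lemma 2 gives

$$\|F(x)\|\le\sum_{S\neq\emptyset}\ \prod_\gamma\sqrt{|S\cap\gamma|!}\ \|F_S(x)\| .\tag{6}$$

Let $\tau_S$ consist of $S$ and the lines on the paths from the root to $S$. Let $F'$ range over the maximal sub-branches disjoint from $S$. We claim that

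$$\|F_S\|_*\le C^{|\tau_S|}\pi(\tau_S)\prod_{F'}\|F'\|_\infty .\tag{7}$$

For a single leg this is Lemma 4. In (5), at least one $F_i$ meets $S$, because $S\ne\emptyset$. Move that factor to the left and estimate it in $\|\cdot\|_*$. By (3), the other factors need only be estimated in $\|\cdot\|_\infty$, which is at most $\|\cdot\|_*$ for those that meet $S$. Lemma 4 then handles the convolution. This proves (7) by induction.

Put $M(F)=\|F\|_\infty\big/\big(\pi(F)\prod_\gamma\sqrt{n_\gamma(F)!}\big)$. From (6), (7) and $a!\,b!\le(a+b)!$ we obtain

$$M(F)\le\sum_{S\neq\emptyset}C^{|\tau_S|}\prod_{F'}M(F').$$

Iterating gives a sum over partitions of the lines and loop legs of $F$ into connected sets $\tau$. Each partition contributes $C^{|F|}$. Each $\tau$ has a unique element nearest the root, and the set of these elements determines the partition. So there are at most $2^{|F|}$ terms. ∎

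### 3.4 Paths

Let $\kappa_i(x)=\check g_i(\pm x+z_i)$ for $1\le i\le r$, where $g_i$ has scale $\varepsilon^{(i)}$. Let $B_i$ be bounded periodic functions whose values are operators on $\mathcal F$. Put

$$K(x,y)=\int\kappa_1(x-x_1)B_1(x_1)\kappa_2(x_1-x_2)\cdots B_{r-1}(x_{r-1})\kappa_r(x_{r-1}-y)\,dx_1\cdots dx_{r-1}.$$

For $\theta\in\mathbb R^{d+1}$, let $K_\theta$ be obtained by replacing each symbol $\hat\kappa_i(k)=g_i(\pm k)e^{\pm ikz_i}$ with $\hat\kappa_i(k+\theta)$.

**Lemma 6.** *Let $\varepsilon=\min_i\varepsilon^{(i)}$ and $\Pi=(1+\sum_i|z_i|)^N\prod_i(C/\varepsilon^{(i)})\prod_i\|B_i\|_\infty$. Then for $|\alpha|\le N$,*

$$\|\partial_\theta^\alpha K_\theta\|_{L^2(X;\mathcal F)\to L^2(X;\mathcal F)}\le\varepsilon^{-|\alpha|}\Pi,\qquad\sup_x\int\|K(x,y)\|\,dy\le\beta^{N+1}\Pi .$$

*Proof.* The first bound follows from Plancherel and Leibniz's rule.

The symbols are supported in sets of bounded $\int_k$-measure. So the kernels of the first and last factors have $L^2$ norm at most $C$ times the supremum of their symbols. Hence $\|\partial_\theta^\alpha K_\theta(x,y)\|$ obeys the same bound as the operator norm, up to a constant. For $r=1$ this is immediate.

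For $\theta\in\{0\}\times\frac{2\pi}L\mathbb Z^d$ we have $K_\theta(x,y)=e^{-i\theta(x-y)}K(x,y)$. Taking $N$-th differences in $\theta$ gives

$$\|K(x,y)\|\le C\beta^N(1+|\mathbf x-\mathbf y|)^{-N}\Pi .$$

Integrate over $y$ and enlarge the constant in $\Pi$. ∎

### 3.5 Cutting large trees

We prove (i). Insert (2), choose a root vertex, and let $n$ be the number of loop legs.

Call a vertex *heavy* if it and its descendants carry more than $J$ loop legs. At most $n/J$ heavy vertices have no heavy child. The *core* is the smallest subtree containing the root, the heavy vertices and the vertices with external legs. *Mark* the root, the vertices with external legs, and the core vertices whose number of children in the core is not one. The marked vertices divide the core into at most $2(n/J+m)$ paths.

Every branch $F$ attached to the core has at most $J$ loop legs. Hence

$$n_\gamma(F)!\le\min(n_\gamma,J)^{n_\gamma(F)} .$$

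Fix the positions of the marked vertices and integrate over the others. The result is the vacuum expectation of a product of path kernels $K$ and of branches attached to marked vertices. In each path, $B_i$ is the product of the even number of branches attached to an interior vertex.

Bound this expectation by the product of the operator norms. Apply Lemma 5 to all branches attached to the core. Then integrate over the marked positions, from the ends towards the root, using Lemma 6. Offsets at the two ends of a path can be removed by shifting $x$ and $y$. So each factor $(1+\rho_u)^N$ is needed at most once.

The root integral gives $\beta L^d$. Since $\beta\le4^J$, the remaining powers of $\beta$ are at most

$$\beta^{2(N+1)(n/J+m)}\le C^n\beta^{2(N+1)m}.$$

This proves (i) for large $A$.

The same argument applies to a branch $F$ of any size, with its free end as a fixed root and $m=0$. It gives

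$$\|F\|_\infty\le w(F).\tag{8}$$

Here $w(F)$ is the part of (1) that belongs to $F$, each loop leg contributing $A(\varepsilon_\gamma\min(n_\gamma,J))^{1/2}$.

We now prove (ii). Consider the tree path, with $r\ge0$ lines, between the two external legs. Let $B_0,\dots,B_r$ be the products of the branches at its vertices. The function $\langle\Omega,B_0(x_0)\cdots B_r(x_r)\Omega\rangle$ of the positions of these vertices is a translation-invariant trigonometric polynomial. Write it as $\sum_qc_q\prod_{i=1}^re^{iq_i(x_{i-1}-x_i)}$. If $z$ is the difference of the two external offsets, then

$$\hat T(k)=\pm e^{ikz}\sum_qc_q\prod_{i=1}^r\hat\kappa_i(k-q_i).\tag{9}$$

We use (9) to define $\hat T$ on all of $\mathbb R\times\mathbb T^d$.

Apart from the prefactor, the restriction of $\hat T(\cdot+\theta)$ to $X^*$ is the symbol of the convolution operator $\langle\Omega,B_0K_\theta B_r\Omega\rangle$. (For $r=0$ it is the constant $\langle\Omega,B_0\Omega\rangle$.) A symbol is bounded by the operator norm. So (ii) follows from Lemma 6 and (8). ∎

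## 4. The renormalization group

We work with even formal Grassmann series whose kernels are finite measures. Write $(\mathbf E_gU)(\phi)=\int U(\psi+\phi)\,d\mu_g(\psi)$. The Grassmann form of the interaction is again denoted by $V$.

We use the Brydges–Kennedy tree formula in its fermionic form [AR, SW]. As a power series in $U$,

$$-\log\mathbf E_ge^{-U}=\sum_{n\ge1}\frac{(-1)^{n-1}}{n!}\sum_\tau\int_{[0,1]^\tau}\!ds\ \mathbf E_{M(s)\otimes g}\prod_{ab\in\tau}\Delta_{ab}\prod_{a=1}^nU(\phi_a)\Big|_{\phi_a=\phi}.\tag{10}$$

Here $\tau$ runs over the trees on $\{1,\dots,n\}$, and $\Delta_{ab}$ contracts one leg of copy $a$ with one leg of copy $b$ using $g$. The matrix $M(s)$ has unit diagonal, and $M_{ab}$ is the minimum of $s$ on the path from $a$ to $b$. It is positive semidefinite, so $M_{ab}=\xi_a\cdot\xi_b$ with real unit vectors $\xi_a$.

If $U=\int T\,d\nu(T)$ is a superposition of tree diagrams, its *total weight* is $\int w(T)\,d|\nu|(T)$. If $g$ is a propagator of some scale, (10) again yields such a superposition. Each term has $n-1$ new lines and at most one new group.

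### 4.1 The first step

Fix a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put

$$D_0=ik_0+e,\qquad\chi_0=\chi(|D_0|),\qquad g_{-1}=(1-\chi_0)/D_0 .$$

Kernels at equal times are defined by the limit $x_0\to0^-$.

Integrating out $g_{-1}$ is the insulator estimate of [FKT1], at positive temperature. We recall the argument.

Pedra and Salmhofer [PS] prove that the free covariance has determinant bound $2$. That is, an $n\times n$ matrix of its values, multiplied entrywise by inner products of unit vectors, has determinant at most $2^{2n}$ in modulus. The covariance $\chi_0/D_0$ has a bounded Gram constant, by Lemma 3 and a dyadic sum. By the Laplace expansion, $g_{-1}$ has determinant bound $C$.

The function $g_{-1}-(ik_0+1)^{-1}$ and all its derivatives are integrable. By Poisson summation,

$$\int_X(1+\operatorname{dist}(x,0))^N|\check g_{-1}(x)|\,dx\le C .$$

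Insert these bounds in (10), and estimate the tree lines in weighted $L^1$. The term of order $\lambda^n$ has degree at most $2n+2$, and its weighted $L^1$ norm per unit volume is at most $(C|\lambda|)^n$.

So for small complex $\lambda$, uniformly in $\beta$ and $L$,

$$\mathbf E_{g_{-1}}e^{-\lambda V}=\mathrm{const}\cdot e^{-V_0},$$

with a nonzero constant and $V_0$ holomorphic in $\lambda$. The degree $m$ part $V_{0,m}$ is a superposition of one-vertex diagrams of total weight at most

$$\eta^{\max(1,\,m/2-1)}\qquad\text{whenever }\eta\ge K_0|\lambda|,\tag{11}$$

where $K_0$ is a constant. Every vertex conserves the number of particles of each spin. The vertices of first order in $\lambda$ have zero time offsets. The other vertices of degree $2$ or $4$ have total weight $O(\eta^2)$.

### 4.2 The flow for given propagators

Let $g_j$ be propagators of scale $\varepsilon_j$, for $0\le j<J$. Define $V_{j+1}$, without constant term, by applying (10) to

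$$\mathbf E_{g_j}e^{-(V_j-V_{j,2})}=\mathrm{const}\cdot e^{-V_{j+1}}.\tag{12}$$

**Proposition 7.** *Assume (11) and $\eta J\le c_1$, with $c_1$ small. Then these expansions converge, the constant in (12) is nonzero, and $V_{j,m}$ has total weight at most $C\varepsilon_j^{2-m/2}$. Moreover,*

$$V_{j+1,4}=V_{j,4}+Q_j,\qquad V_{j+1,2}=\operatorname{tad}_jV_{j,4}+R_j .\tag{13}$$

*The total weights of $Q_j$ and $R_j$ are at most $C\eta^2$ and $C\eta^2\varepsilon_j$, respectively. The operation $\operatorname{tad}_j$ contracts two external legs with $g_j$, and multiplies total weights by at most $C\varepsilon_j$.*

*Proof.* Let $v_{j,m}$ be $\varepsilon_j^{m/2-2}$ times the total weight of $V_{j,m}$. Put

$$f(r)=\sum_{m\ge4}v_{j,m}r^m,\qquad Y(r)=\sum_mY_mr^m=\sum_{n\ge1}\frac{A^{n-1}}{n!}\sum_\tau\prod_{a=1}^nf^{(\deg_\tau a)}(r).$$

The series $Y$ counts the choices of the new tree lines. Next choose which $n$ of the remaining legs form the new group. By (1),

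$$v_{j+1,m}\le2^{4-m}\sum_{n\ \rm even}\binom{m+n}nY_{m+n}\big(A^2\min(n,J)\big)^{n/2}.\tag{14}$$

The same bound holds for the constant term, $m=0$.

There are $(n-2)!/\prod_a(d_a-1)!$ trees with degrees $d_a$. So for $n\ge2$ and $s>0$, the sum over $\tau$ in $Y$ is at most $(n-2)!\,s^{2-n}f'(r+s)^n$. Therefore

$$Y(r)-f(r)\le Af'(r+s)^2\qquad\text{if }Af'(r+s)\le s .\tag{15}$$

The series $Y-f$ starts at degree $6$.

Set $R^2=1/(5000A\eta)$. We prove by induction that

$$v_{j,4}\le2\eta,\qquad\sum_{m\ge6}v_{j,m}R^m\le\eta R^4 .\tag{16}$$

For $j=0$ this follows from (11).

Given (16), we have $f(R)\le3\eta R^4$, so $f'(0.75R)\le12\eta R^3$. Apply (15) with $r=0.55R$ and $s=0.2R$. This gives

$$\sum_{m\ge6}Y_m(0.55R)^m\le\Big(0.55^6+\frac{144}{5000}\Big)\eta R^4\le\frac{\eta R^4}{16}.\tag{17}$$

For small $c_1$ we have $A\sqrt J\le R/20$. Then (14) and (17) give

$$\sum_{m\ge6}v_{j+1,m}R^m\le16\sum_{m\ge6}Y_m\big(R/2+A\sqrt J\big)^m\le\eta R^4 .$$

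From (17) we also get $Y_m\le C\eta^2(C\eta)^{m/2-3}$ for $m\ge6$. For $m\in\{0,2,4\}$ and $m+n\ge6$, use

$$\min(n,J)^{n/2}\le n^3J^{(m+n)/2-3}.$$

These terms of (14) sum to at most

$$C\eta^2\sum_{n\ge6-m}n^7(C\eta J)^{(m+n)/2-3}\le C\eta^2 .$$

The only other terms contain $Y_4=v_{j,4}$. This proves (13). It also gives $v_{j+1,4}\le\eta+CJ\eta^2\le2\eta$, which closes the induction.

By Proposition 1(i), every kernel in (10) converges absolutely, including the constant term. To justify (12), multiply $V_j-V_{j,2}$ by a parameter $z$. Since $g_j$ has finite rank on $X^*$, each kernel on the left of (12) is a polynomial in $z$. So the power series identity holds at $z=1$. ∎

Let $\sigma_j$ be the superposition of the functions $\hat T$ over the diagrams of $V_{j,2}$ with external spins $\uparrow$. Propositions 1(ii) and 7 give

$$|\partial^\alpha\sigma_j|\le C\eta\,\varepsilon_j^{1-|\alpha|}\quad(|\alpha|\le N),\qquad|\nabla\sigma_j|\le C(\eta\varepsilon_j+\eta^2).\tag{18}$$

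For the second bound, write

$$V_{j+1,2}=\operatorname{tad}_jV_{0,4}+\sum_{i<j}\operatorname{tad}_jQ_i+R_j .\tag{19}$$

The diagrams of $\operatorname{tad}_jQ_i$ have $\varepsilon(T)\ge\varepsilon_i$, and $\sum_{i\le j}\varepsilon_j/\varepsilon_i\le2$.

### 4.3 Choice of the propagators

As in [BGM], we absorb the quadratic terms into the covariance. Let $\lambda\in I_\beta$ and $\eta=K_0|\lambda|$, so that $\eta J\le Cc$. Define recursively

$$D_{j+1}=D_j+\chi_j\sigma_j,\qquad\chi_{j+1}=\chi\Big(\frac{|D_{j+1}|}{\varepsilon_{j+1}}\Big),\qquad g_j=\frac{\chi_j-\chi_{j+1}}{D_{j+1}}.$$

The function $\sigma_j$ involves only the $g_i$ with $i<j$. We check by induction that $g_j$ is a propagator of scale $\varepsilon_j$.

Assume (18) up to index $j$. Successively for $i\le j+1$, the product and chain rules give

$$\|D_i-D_0\|_{C^1}\le C\eta J,\qquad|\partial^\alpha(D_i-D_0)|\le C\eta\,\varepsilon_i^{1-|\alpha|}\quad(2\le|\alpha|\le N),\tag{20}$$

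and $|\partial^\alpha\chi_i|\le C'\varepsilon_i^{-|\alpha|}$. For small $c$, the constant $C'$ depends only on $d$, $e$ and $\chi$.

The interaction is invariant under spin rotations. It is also invariant under the antilinear anti-automorphism $\psi(x_0,\mathbf x)\leftrightarrow\bar\psi(-x_0,\mathbf x)$. Each step preserves both symmetries. So on $X^*$ the quadratic part $V_{j,2}$ has the scalar symbol $\sigma_j$, and $D_i(-k_0,\mathbf k)=\overline{D_i(k_0,\mathbf k)}$.

It follows that, for each lattice momentum $\mathbf k$, the function $\operatorname{Im}(D_i-D_0)$ vanishes at some $k_0\in[-\pi/\beta,\pi/\beta]$. With (20) and $L\ge\beta$, this gives

$$|\operatorname{Im}D_i(k)-k_0|\le\tfrac1{10}\big(|k_0|+1/\beta\big)\quad\text{on }\mathbb R\times\mathbb T^d .\tag{21}$$

Since $|\sigma_j|\le\varepsilon_j/2$, we have $\chi_j=1$ wherever $\chi_{j+1}\neq0$. So on the support of $g_j$,

$$|D_{j+1}|\ge\varepsilon_{j+1},\qquad|D_j|\le2\varepsilon_j .$$

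By (20) and (21), this support lies in the shell of width $3\varepsilon_j$ defined by $E=\operatorname{Re}D_j(0,\cdot)$. The derivative bounds on $g_j$ follow, with $A_0$ depending only on $d,e,\chi$. We choose $A_0$ so that $|D_{j+1}|\ge\varepsilon_{j+1}/2$ would suffice. This completes the induction. The constants are chosen in the order $A_0,A,c_1,c$.

At Matsubara frequencies, (21) gives $|D_i|\ge0.8|k_0|>2/\beta$. In particular $\chi_J=0$ there.

**Complex couplings.** Fix $\lambda_*\in I_\beta$, take $\eta=2K_0c/\log\beta$, and freeze the cutoffs $\chi_i$ at their values for $\lambda_*$. Suppose $\sigma_0,\dots,\sigma_j$ are holomorphic and obey (18) on a disc about $\lambda_*$. Shrink the disc by a factor depending only on $\beta$. By Cauchy's estimate, $D_{j+1}$ then stays within $1/(10\beta)$ of its value at $\lambda_*$. So $g_j$ remains a propagator of scale $\varepsilon_j$, and $\sigma_{j+1}$ is holomorphic and obeys (18).

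After $J$ steps we have a disc whose radius does not depend on $L$ or $\lambda_*$. On it the whole construction is valid, and $|D_i|\ge|k_0|/2$ at Matsubara frequencies. Let $\mathcal U$ be the union of these discs.

## 5. Proof of parts (a) and (b)

By the Dyson series and Wick's rule, the constant term of $\mathbf E_{1/D_0}e^{-\lambda V}$ is $Z_L(\lambda)/Z_L(0)$. All its kernels are entire in $\lambda$, by the determinant bound. When $Z_L\ne0$, write this series as $\mathrm{const}\cdot e^{-W}$. Then $W$ generates the connected amputated functions:

* $G=D_0^{-1}-tD_0^{-2}$, where $t$ is the symbol of the quadratic part of $W$.
* For $m\ge4$, $S_m^T$ is, up to sign, the $m$-th derivative of $W$ at zero with a free propagator on each leg.

Let $P_j=\chi_j/D_j$ on $X^*$, and define $W_j$ by $\mathbf E_{P_j}e^{-V_j}=\mathrm{const}\cdot e^{-W_j}$. Since $P_J=0$, we have $W_J=V_J$. Also

$$1+P_j\sigma_j=\frac{D_{j+1}}{D_j}\neq0,\qquad\frac{P_j}{1+P_j\sigma_j}=g_j+P_{j+1}.$$

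Complete the square in the finite-dimensional Gaussian integral and use (12). By downward induction, the constants are nonzero and

$$W_j(\phi)=\Big(\bar\phi,\frac{\sigma_jD_j}{D_{j+1}}\phi\Big)+W_{j+1}\Big(\frac{D_j}{D_{j+1}}\phi\Big).\tag{22}$$

The multiplier acts on $\bar\phi$ by its transpose.

The semigroup identity $\mathbf E_{1/D_0}=\mathbf E_{P_0}\mathbf E_{g_{-1}}$ holds on $e^{-\lambda V}$ order by order in $\lambda$, hence on the disc of §4.1. So $Z_L\neq0$ on $\mathcal U$, and $W=W_0$. For $m\ge4$, (22) shows that $S^T_m$ is obtained from $V_{J,m}$ by attaching $1/D_J$ to each leg.

**The self-energy.** Set $\sigma_{-1}=0$, $\chi_{-1}=1$ and $D_{-1}=D_0$. For $0\le n\le J$ define

$$\Sigma^{[n]}_n=\sigma_n,\qquad\Sigma^{[n]}_j=\sigma_j+\frac{\Sigma^{[n]}_{j+1}}{1-g_j\Sigma^{[n]}_{j+1}}\quad(-1\le j<n).\tag{23}$$

The following estimates hold for every $n$, so we omit the superscript.

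The norm $\|h\|_{(\beta)}=\sum_{|\alpha|\le N}\beta^{-|\alpha|}\|\partial^\alpha h\|_\infty/\alpha!$ is submultiplicative. We have $\|\sigma_j\|_{(\beta)}\le C\eta\varepsilon_j$ and $\|g_j\|_{(\beta)}\le C/\varepsilon_j$. Downward induction gives

$$\|\Sigma_j\|_{(\beta)}\le C\eta\,\varepsilon_j .\tag{24}$$

Differentiating (23) and using (18), we find

$$\|\nabla\Sigma_j\|_\infty\le C(\eta\varepsilon_j+\eta^2)+(1+C\eta)\|\nabla\Sigma_{j+1}\|_\infty .$$

Since $\eta J$ is small, this yields

$$\|\Sigma_{-1}\|_{C^1}\le C\eta .\tag{25}$$

Put $\mathcal D_j=D_j+\chi_j\Sigma_j$. From $g_jD_{j+1}=\chi_j-\chi_{j+1}$ we get

$$\mathcal D_{j+1}=(1-g_j\Sigma_{j+1})\mathcal D_j,\qquad\text{hence}\qquad\tfrac12|\mathcal D_j|\le|D_0+\Sigma_{-1}|\le2|\mathcal D_j| .\tag{26}$$

Now take $n=J$ and put $\Sigma=\Sigma_{-1}^{[J]}$. At Matsubara frequencies $\mathcal D_J=D_J$, so no $\mathcal D_j$ vanishes there.

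We claim that the quadratic part of $W_j$ has symbol $t_j=\Sigma_jD_j/\mathcal D_j$. This is true for $j=J$. If it holds for $j+1$, then (23) and (26) give $t_{j+1}=(\Sigma_j-\sigma_j)D_{j+1}/\mathcal D_j$. By (22),

$$t_j=\frac{D_j}{D_{j+1}}\Big(\sigma_j+\frac{D_j(\Sigma_j-\sigma_j)}{\mathcal D_j}\Big)=\frac{\Sigma_jD_j}{\mathcal D_j}.$$

The same formula for $t_{j+1}$ at $j=-1$ gives $t_0=\Sigma D_0/(D_0+\Sigma)$. Hence $G=1/(D_0+\Sigma)$.

Together with (25), this proves (b) for finite $L$. The stated symmetry is obtained by averaging $\Sigma(k_0,\mathbf k)$ with $\overline{\Sigma(-k_0,\mathbf k)}$. This does not change $\Sigma$ on $X^*$ and increases none of the norms.

**Clustering.** Both $1/D_J$ and $G$ have the form $1/(ik_0+a(k))$. Here $a$ and its derivatives up to order $N$ are bounded by $\beta^C$, and $|ik_0+a|\ge|k_0|/4$ at Matsubara frequencies. After subtracting $(ik_0+1)^{-1}$, these functions and their spatial derivatives are bounded by $\beta^C/k_0^2$.

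Summation by parts therefore bounds their kernels by $\beta^C(1+|\mathbf x|)^{-N}$, uniformly in time. Propositions 1(i) and 7 now give the bound on $S_m^T$, uniformly on $\mathcal U$.

**The thermodynamic limit.** The Taylor coefficients of $S^T_m$ at $\lambda=0$ converge as $L\to\infty$. Indeed, they are finite sums of connected Feynman graphs whose propagators decay rapidly at fixed $\beta$. Vitali's theorem gives convergence on $\mathcal U$.

The same argument applies to the pressure, whose derivative $-L^{-d}\langle V\rangle$ is uniformly bounded on $\mathcal U$.

Finally, by (24) the functions $\Sigma$ are bounded in $C^N$ uniformly in $L$, and $N\ge3$. So a subsequence converges locally in $C^2$. Its limit represents the infinite-volume $G$ and inherits all the bounds. ∎

## 6. Proof of part (c)

Here $\lambda$ is real and $\eta=K_0|\lambda|$. By the last paragraph we may take $L$ finite. We show that orders above $J$ are negligible. We then treat the lower orders graph by graph, with the overlapping loop method of [FST].

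### 6.1 A volume bound

**Lemma 8.** *Assume (R) and (K). There is $\delta_1>0$ such that, for real $E$ with $\|E-e\|_{C^2}\le\delta_1$, all $\mathbf q$, all signs and all $a,b,\varepsilon>0$,*

$$\big|\{(\mathbf p,\mathbf p'):|E(\mathbf p)|\le a,\ |E(\mathbf p')|\le b,\ |E(\mathbf q\pm\mathbf p\pm\mathbf p')|\le\varepsilon\}\big|\le C\,ab\,\varepsilon\log(2+1/\varepsilon).$$

*Proof.* Since $|\{|E|\le t\}|\le Ct$, we may assume $a,b,\varepsilon\le\delta_1/2$. Let $S,S'$ be level sets of $E$, at levels of modulus at most $\delta_1$. On $S\times S'$ put $h=E(\mathbf q\pm\mathbf p\pm\mathbf p')$. This function has uniformly bounded $C^2$ norm. By the coarea formula, it suffices to bound the area of $\{|h|\le\varepsilon\}$.

We first show that

$$\operatorname{area}\{|h|\le\delta_1,\ |\nabla h|\le t\}\le Ct^2 .\tag{27}$$

*The case $d\ge3$.* Let $\vartheta$ be the sine of the angle between the normals at $\mathbf p$ and $\mathbf p'$. Where $|h|\le\delta_1$, the vector $\nabla E(\mathbf q\pm\mathbf p\pm\mathbf p')$ has length bounded below. Projecting it on the two tangent spaces gives $|\nabla h|\ge\vartheta/C$.

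By (K), in each of finitely many charts two components of the normal are a bi-Lipschitz function of two coordinates, the other coordinates being fixed. This persists under small $C^2$ perturbations. So $\{\vartheta\le t\}$ has area at most $Ct^2$.

*The case $d=2$.* First take $E=e$ and both levels zero. At a point where $h=0$ and $\nabla h=0$, the three normals are parallel. By convexity and central symmetry, the three curvatures are then equal. In arclength coordinates $s,s'$, the Hessian of $h$ is a nonzero multiple of the form

$$(s+s')^2\pm s^2\pm s'^2 .$$

This form has determinant $-1$ or $3$, so it is nondegenerate.

By compactness, the set of all $(\mathbf q,\mathbf p,\mathbf p')$ has a finite cover by charts, on each of which one of three things holds: $|h|$ is bounded below, $|\nabla h|$ is bounded below, or $\nabla h$ is bi-Lipschitz in $(s,s')$. These alternatives persist for small $\delta_1$. This proves (27).

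By (27), the region $|\nabla h|\le\sqrt\varepsilon$ contributes at most $C\varepsilon$.

For each dyadic $t$ between $\sqrt\varepsilon$ and $C$, cover $S\times S'$, with bounded overlap, by coordinate cubes of side $t/C'$ with $C'$ large. A cube that meets $\{|h|\le\varepsilon,\ t\le|\nabla h|\le2t\}$ lies in $\{|h|\le\delta_1,\ |\nabla h|\le3t\}$. On such a cube one partial derivative of $h$ has modulus at least $t/C$. So $\{|h|\le\varepsilon\}$ occupies a fraction at most $C\varepsilon/t^2$ of it. By (27), each $t$ contributes at most $C\varepsilon$. ∎

### 6.2 High orders

Keep the propagators fixed, and multiply each vertex of $V_0$ of degree $m$ by $u^{\max(1,m/2-1)}$. This replaces $\eta$ with $\eta|u|$ in (11). Proposition 7 and (24) therefore hold for

$$|u|\le U:=c_1/(\eta J),$$

after decreasing $c_1$ if necessary. We have $U\ge64$ for small $c$.

Thus $\Sigma_0^{[n]}(u)$ is holomorphic on this disc, with $C^2$ norm at most $C\beta^2$. By Cauchy's estimate, the terms of order above $J$ in $u$ have, at $u=1$, total $C^2$ norm at most

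$$C\beta^2U^{-J-1}\le C\,16^J\,64^{1-J}\,\eta^2J^2\le C\eta^2 .\tag{28}$$

### 6.3 Cancellation of reducible graphs

In this subsection all identities are between formal power series in $u$.

Expand the determinants. This gives the usual Feynman graphs with vertices from $V_0$, in which a line labelled $j$ carries $g_j$. Each graph comes with a spanning tree, and (9) routes the external momentum through that tree.

The $s$-integrals in (10) give the probability of obtaining this tree by the following rule [RW]. Inspect the lines in order of increasing label, breaking ties uniformly at random, and keep each line that closes no cycle. To see this, give the lines of one step independent uniform marks in $[0,1]$. Then $M_{ab}(s)$ is the probability that a further line $ab$ has a smaller mark than every line on the tree path from $a$ to $b$.

A *bridge* is a line whose removal disconnects the graph. In a two-legged graph with even vertices, every bridge separates the two external legs and carries their momentum and spin. The random spanning tree is independent on the two sides of a bridge. So amplitudes factor across bridges for all $k\in\mathbb R\times\mathbb T^d$.

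**Lemma 9.** *$\Sigma_0^{[n]}$ is the sum of the bridgeless graphs of $\sigma_0,\dots,\sigma_n$.*

*Proof.* An *$i$-cluster* is a component of the subgraph formed by all vertices and the lines with label less than $i$. Its legs are the legs of its vertices not used by those lines. By (12), $\sigma_j$ is the sum of the connected two-legged graphs with labels less than $j$ that have no two-legged $i$-cluster for any $i<j$.

Call a two-legged cluster *transversal* if each of its legs is external or lies on a bridge. Otherwise call it an *insertion*.

A cycle through one leg of an insertion must use the other leg. An insertion also contains no bridge. Otherwise, by parity, each side of that bridge would have exactly one further leg, and a cycle through this leg would have to use the bridge. So an insertion lies inside one bridgeless block, and its presence depends only on that block.

Let $\Gamma_j$ be the sum of the connected two-legged graphs with labels less than $n$ that satisfy three conditions:

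* there is no insertion;
* all bridges have labels less than $j$;
* there is no transversal $i$-cluster for $i<j$.

Then $\Gamma_n=\sigma_n$, and $\Gamma_0$ is the bridgeless sum in the statement.

In a graph of $\Gamma_j$, a transversal $j$-cluster must be the whole graph. This happens exactly for the graphs of $\sigma_j$. So cutting a graph of $\Gamma_{j+1}$ at its bridges of label $j$ gives an arbitrary chain of graphs of $\Gamma_j-\sigma_j$. Therefore

$$\Gamma_{j+1}=\frac{\Gamma_j-\sigma_j}{1+g_j(\Gamma_j-\sigma_j)} .$$

This is equivalent to (23), so $\Gamma_j=\Sigma_j^{[n]}$. ∎

### 6.4 Low orders

We prove by induction on $n$, with constants independent of $n$, that

$$\|\Sigma_{-1}^{[n]}\|_{C^2}\le C(\eta+\eta^2J^2),\qquad\|\partial_{k_0}\Sigma^{[n]}_{-1}\|_\infty\le C\eta^2 .\tag{29}$$

Since $g_{-1}$ has bounded derivatives, it suffices by (23) to prove these bounds for $\Sigma_0^{[n]}$. For $n=0$ they follow from §4.1.

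Assume (29) for $n-1$, and put $E=e+\operatorname{Re}\Sigma_{-1}^{[n-1]}(0,\cdot)$. For small $c$, Lemma 8 applies to $E$.

Let $j\le n-1$. On the support of $g_j$ we have $|D_j|\le2\varepsilon_j$ and $|k_0|\le3\varepsilon_j$. By (24)–(26),

$$|E(\mathbf k)|\le C\varepsilon_j\quad\text{on }\operatorname{supp}g_j .\tag{30}$$

Let $T$ be a two-legged diagram of order at most $J$ in $u$. Its graphs have at most $J$ loops, because the number of loops is $\sum(m/2-1)$, summed over the degrees $m$ of the vertices. So the determinant of a group has at most

$$(n_\gamma/2)!\le\min(n_\gamma,J)^{n_\gamma/2}$$

terms. This factor is already present in $w(T)$.

In each bridgeless term, bound the tree lines by their suprema, and the loop lines by $\int_k|g_\gamma|\le C\varepsilon_\gamma$. Derivatives in $k$ act only on the path in (9). We take $A$ large enough that $w(T)$ also absorbs these constants and the number of terms in Leibniz's rule.

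If the path has no line, all derivatives of order at most two are bounded by $Cw(T)$.

Otherwise, let $\ell$ be a line of smallest scale $\varepsilon$ on the path. Deleting $\ell$ splits the tree into two parts, each with one external leg. By parity, an odd number of lines of the graph join these parts. As $\ell$ is not a bridge, at least two loop lines do so.

Let these two lines have momenta $p,p'$ and scales $\varepsilon',\varepsilon''$. The spatial momentum of $\ell$ is $\mathbf q\pm\mathbf p\pm\mathbf p'$, with $\mathbf q$ independent of $p$ and $p'$. Keep the support condition (30) for $\ell$, and sum over $p,p'$ first.

Since $1/L\le1/\beta$ and $E$ is Lipschitz, the lattice sums are bounded by volumes with comparable widths. Lemma 8 therefore replaces the factor $\varepsilon'\varepsilon''$ with $C\varepsilon'\varepsilon''\,\varepsilon\log(2+1/\varepsilon)$. So for $|\alpha|\le2$, the $\alpha$-th derivative of the bridgeless part of $\hat T$ is at most

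$$C\,w(T)\,\varepsilon^{1-|\alpha|}\log(2+1/\varepsilon).$$

In both cases, for $T$ in $V_{j+1,2}$:

* derivatives of order at most one are bounded by $C(j+1)\,w(T)$;
* second derivatives are bounded by $CJ\,w(T)/\varepsilon(T)$, and by $Cw(T)$ if $T$ has no line.

Now use the decomposition (19). The $C^2$ norms sum to at most

$$C\sum_{j<J}\Big(\eta\varepsilon_j+\sum_{i\le j}\eta^2J\,\frac{\varepsilon_j}{\varepsilon_i}\Big)\le C(\eta+\eta^2J^2).$$

For the frequency derivative, note that the first-order vertices in $\sigma_0$ and in $\operatorname{tad}_jV_{0,4}$ have zero time offsets. Their contributions do not depend on $k_0$. The other diagrams of $V_{j+1,2}$ have total weight at most $C\eta^2(j+1)\varepsilon_j$, and those of $V_{0,2}$ at most $C\eta^2$. They contribute at most

$$C\eta^2\sum_{j\ge0}(j+1)^2\varepsilon_j\le C\eta^2 .$$

Together with Lemma 9 and (28), this proves (29) for $n$. The inductive hypothesis was used only to check that $\|E-e\|_{C^2}\le\delta_1$, so the constants do not grow with $n$. Taking $n=J$ proves (c). ∎

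## References

* [AH] S. Agmon, L. Hörmander, *Asymptotic properties of solutions of differential equations with simple characteristics*, J. Analyse Math. 30 (1976).
* [AR] A. Abdesselam, V. Rivasseau, *Explicit fermionic tree expansions*, Lett. Math. Phys. 44 (1998).
* [BGM] G. Benfatto, A. Giuliani, V. Mastropietro, *Fermi liquid behavior in the 2D Hubbard model at low temperatures*, Ann. Henri Poincaré 7 (2006); cond-mat/0507686.
* [C] M. R. Christiansen, *Hilbert–Schmidt estimates for fermionic 2-body operators*, arXiv:2305.00834.
* [DMR1] M. Disertori, J. Magnen, V. Rivasseau, *Interacting Fermi liquid in three dimensions at finite temperature: Part I: Convergent contributions*, Ann. Henri Poincaré 2 (2001); cond-mat/0012270.
* [DMR2] M. Disertori, J. Magnen, V. Rivasseau, *Parametric cutoffs for interacting Fermi liquids*, arXiv:1105.4138.
* [DR] M. Disertori, V. Rivasseau, *Interacting Fermi liquid in two dimensions at finite temperature, I, II*, Commun. Math. Phys. 215 (2000).
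* [FKT1] J. Feldman, H. Knörrer, E. Trubowitz, *Single scale analysis of many fermion systems. Part 1: Insulators*, Rev. Math. Phys. 15 (2003).
* [FKT2] J. Feldman, H. Knörrer, E. Trubowitz, *A two dimensional Fermi liquid, Parts 1–3*, Commun. Math. Phys. 247 (2004).
* [FMRT] J. Feldman, J. Magnen, V. Rivasseau, E. Trubowitz, *An infinite volume expansion for many fermion Green's functions*, Helv. Phys. Acta 65 (1992).
* [FST] J. Feldman, M. Salmhofer, E. Trubowitz, *Perturbation theory around non-nested Fermi surfaces I*, J. Stat. Phys. 84 (1996); *Regularity of the moving Fermi surface: RPA contributions*, Comm. Pure Appl. Math. 51 (1998).
* [MR] J. Magnen, V. Rivasseau, *A single scale infinite volume expansion for three dimensional many fermion Green's functions*, Math. Phys. Electron. J. 1 (1995).
* [OS] K. Osterwalder, R. Schrader, *Euclidean Fermi fields and a Feynman–Kac formula for boson–fermion models*, Helv. Phys. Acta 46 (1973).
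* [PS] W. Pedra, M. Salmhofer, *Determinant bounds and the Matsubara UV problem of many-fermion systems*, Commun. Math. Phys. 282 (2008); arXiv:0707.2810.
* [RW] V. Rivasseau, Z. Wang, *How to resum Feynman graphs*, Ann. Henri Poincaré 15 (2014).
* [S] M. Salmhofer, *Continuous renormalization for fermions and Fermi liquid theory*, Commun. Math. Phys. 194 (1998).
* [SW] M. Salmhofer, C. Wieczerkowski, *Positivity and convergence in fermionic quantum field theory*, J. Stat. Phys. 99 (2000).
* [V] F. L. A. Visconti, *Hilbert–Schmidt norm estimates for fermionic reduced density matrices*, arXiv:2504.03488.
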